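\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.03in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sph}{\mathbb{S}}

\title{Surface singularities that are not homeomorphic to hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that some normal complex surface singularities are not homeomorphic to any surface germ in $\C^3$, even when nonisolated singularities are allowed. For Seifert homology spheres the threshold is four singular fibers. Every one with at most four is the link of a surface in $\C^3$, and for each $k\geq5$ almost none with $k$ singular fibers is. The obstruction applies to arbitrary resolution graphs: a surface in $\C^3$ whose link is a manifold contains a curve whose multiplicity is bounded explicitly by the graph. The proof uses plane sections, knot cobordisms and the $\Upsilon$ invariant of knot Floer homology.
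\end{abstract}

\section{Introduction}

\subsection*{Hypersurface links and the Threshold Theorem}

All surface germs in this paper are reduced and of pure dimension two. A \emph{singularity link} is the link of a normal surface germ. A \emph{hypersurface link} is a closed $3$-manifold homeomorphic to the link of a surface germ $(X,0)\subset(\C^3,0)$, where the singularity of $X$ need not be isolated. Normalization shows that every hypersurface link is a singularity link.

L\^e's conjecture describes the surfaces in $\C^3$ that have one particular manifold, the sphere, as their link. For a general manifold the first question is whether there is any such surface. The problem of characterizing the links of surface singularities in $\C^3$ is recorded in \cite[Problem~11.8]{Sea}. For isolated singularities there is a familiar obstruction: the canonical cycle must be integral. It disappears for nonnormal surfaces. For instance, the germs $z^n=xy^{n-q}$, with $0<q<n$ coprime, realize all lens spaces. To our knowledge, no singularity link has been shown not to be a hypersurface link.

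For $k\geq3$ and pairwise coprime integers $2\leq a_1<\dots<a_k$, let $\Sigma(a_1,\dots,a_k)$ be the Seifert homology sphere with singular fibers of these orders. It is the link of the Brieskorn--Hamm complete intersection cut out in $\C^k$ by $k-2$ general linear combinations of $x_1^{a_1},\dots,x_k^{a_k}$.

\begin{theorem}[Threshold Theorem]\label{thm:threshold}
\leavevmode
\begin{enumerate}
\item[(i)] If $k\leq4$, then $\Sigma(a_1,\dots,a_k)$ is a hypersurface link.
\item[(ii)] If $k\geq5$ and $\Sigma(a_1,\dots,a_k)$ is a hypersurface link, then
\begin{equation}\label{eq:threshold}
 a_1a_2\cdots a_{k-1}<2(k-2)^2a_k^3 .
\end{equation}
\item[(iii)] Fix $k\geq5$. Among the spheres $\Sigma(a_1,\dots,a_k)$ with $a_k\leq N$, the proportion of hypersurface links is $O\bigl(N^{4-k}(\log N)^{k-1}\bigr)$. In particular it tends to zero.
\end{enumerate}
\end{theorem}

For example, $\Sigma(25,27,28,29,31)$ is not the link of any surface in $\C^3$.

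\begin{corollary}\label{cor:dimension}
There are isolated complete intersection surface singularities in $\C^5$ that are not homeomorphic, as germs, to any surface germ in $\C^3$. In particular they admit no injective holomorphic map to $\C^3$. Every normal surface germ admits an injective holomorphic map to $\C^4$.
\end{corollary}

The obstruction comes from a statement about all hypersurface links. Let $\widetilde Y\to Y$ be a good resolution of a normal surface germ. Thus the exceptional curve $E=\sum E_v$ is a simple normal crossings divisor, which we take to be nonempty. Let $K$ be the canonical class of $\widetilde Y$. Call an integral cycle $Z\neq0$ supported on $E$ \emph{anti-nef} if $Z\cdot E_v\leq0$ for all $v$. Such cycles have positive coefficients, and the smallest one is the fundamental cycle $Z_{\min}$. Put
\begin{equation}\label{eq:kappa}
 \kappa=\max\Bigl\{0,\ \sup_{Z\text{ anti-nef}}\frac{(K+E)\cdot Z}{-Z^2}\Bigr\}.
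\end{equation}
This number depends only on the resolution graph. It is finite because the intersection form is negative definite.

\begin{theorem}\label{thm:curve}
Let $(X,0)\subset(\C^3,0)$ be a surface germ whose link is a topological manifold, and fix a good resolution of its normalization. Then $(X,0)$ contains an irreducible curve germ of multiplicity less than $2(\kappa+2)(\kappa+4)$. Consequently, some coefficient of $Z_{\min}$ is less than $2(\kappa+2)(\kappa+4)$.
\end{theorem}

The role of the number four is not special to Seifert manifolds. A \emph{string} is a chain of smooth rational curves of self-intersection at most $-2$, joined to the rest of the graph by a single edge at one end. Its \emph{order} is the absolute value of its determinant.

\begin{theorem}\label{thm:graphs}
Let $X$ be as in Theorem~\ref{thm:curve}, with link $L$. Suppose that the resolution graph is obtained from a connected weighted graph $\Gamma_0$ by attaching $k\geq1$ strings, of orders $a_1\leq\dots\leq a_k$. Then
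\[
 a_1a_2\cdots a_k\leq C\,|\operatorname{Tors}H_1(L;\mathbb Z)|\;a_k^4,
\]
where $C$ depends only on $\Gamma_0$ and $k$. The exponent $4$ cannot be lowered in general.
\end{theorem}

These results fall short of a complete classification. They leave undecided the spheres with $k\geq5$ that satisfy \eqref{eq:threshold}, such as $\Sigma(2,3,5,7,11)$. We do not know whether any of them is a hypersurface link.

\subsection*{Earlier approaches}

Mumford \cite{Mum} recognized smooth points of normal surfaces by their links, and Neumann \cite{Neu} showed that the oriented link determines the minimal good resolution graph. The effect of normalization on the link is described by Luengo and Pichon \cite{LP} and by Michel \cite{Mic}.

Neumann and Wahl \cite{NW} realize a large class of homology spheres, including all Seifert ones, as links of complete intersections of splice type. The equations for $\Sigma(a_1,\dots,a_k)$ have embedding dimension $k$. This does not exclude other realizations, since a Seifert homology sphere can also be the link of a Gorenstein singularity that is not of splice type; see the examples of Luengo, Melle-Hern\'andez and N\'emethi recalled in \cite{NW}.

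Fern\'andez de Bobadilla \cite{Bob} studied L\^e's conjecture through general plane sections and proved it for surfaces containing a smooth curve. The closest work to ours is that of Portilla Cuadrado \cite{Por}. He shows that an injective germ $(\C^2,0)\to(\C^3,0)$ has order at most four, and he announces a proof of the full conjecture, which we do not use. Our method is built on his. From \cite{Por} we take the idea of comparing the transverse knots with a torus knot by means of $\Upsilon$ and Wang's theorem \cite{Wan}, and of setting the outcome against a ramification count. Related cobordism arguments appear in \cite{BL,FK}. The resulting inequality is a local relative of the Matsuoka--Sakai bound for rational cuspidal curves \cite{MS}.

What we add is control of the plane sections when the normalization is singular and its analytic structure is unknown. We then exhibit graphs on which the resulting bound cannot be met, and surfaces showing that the bound has the right order of magnitude.

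\subsection*{Strategy and organization of the proof}

Let $d$ be the multiplicity of $X$, and let $\ell$ be the least multiplicity of an irreducible curve germ in $(X,0)$. A general plane passing near the origin cuts $X$ in a curve $W_s$ with only unibranch singularities. Let $m$ be their largest multiplicity, and put $\mu=1-\chi(W_s)$. In Section~\ref{sec:sections} we prove
\[
 \mu\leq1+(\kappa+1)d,\qquad \ell(m-1)\leq\mu+d-1 .
\]
Thus $m$ is small compared with $d$ when $\ell$ is large.

In Section~\ref{sec:cobordisms} we join the connected sum of the knots of $W_s$ to the torus knot $T(d-1,d)$ by a cobordism of known genus. In Section~\ref{sec:floer} the $\Upsilon$ invariant turns this into
\[
 (d-1)i-\mu\leq m\,\frac{i(i+1)}2\qquad\text{for all integers } i\geq0,
\]
which prevents $m$ from being small. For $i$ near $2\kappa+2$, the analytic invariants $d$, $m$ and $\mu$ can all be eliminated, and Theorem~\ref{thm:curve} follows.

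Section~\ref{sec:graphs} treats graphs with strings. For a Seifert homology sphere with $k$ fibers of order about $a$, the number $\kappa$ is at most of size $a$, while all coefficients of $Z_{\min}$ are at least of size $a^{k-2}$. For large $a$ this is compatible with Theorem~\ref{thm:curve} only when $k\leq4$. The same section gives the equations for $k=4$.

\subsection*{AI disclosure}

This paper, including its proofs, was produced by an AI system.

\section{Plane sections and the resolution graph}\label{sec:sections}

\begin{lemma}[cf.\ \cite{LP,Mic}]\label{lem:homeo}
Let $(X,0)\subset(\C^3,0)$ be a surface germ such that $X\setminus\{0\}$ is a topological manifold near $0$. Then the normalization $\nu\colon(Y,0)\to(X,0)$ is a homeomorphism, and $X$ and $Y$ have homeomorphic links.
\end{lemma}

\begin{proof}
The singular locus has real dimension at most two, so it does not separate any connected open subset of the $4$-manifold $X\setminus\{0\}$. Hence $X$ is irreducible at every point other than $0$. It is irreducible at $0$ as well, because two components would meet along a curve. So $\nu$ is finite and bijective. The link of $Y$ may be computed with the function $|\nu|^2$ \cite{Dur}, which gives the last assertion.
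\end{proof}

Until the end of Section~\ref{sec:floer}, the germ $X=\{F=0\}$, with $F$ reduced, and the resolution $\widetilde Y\to Y$ are as in Theorem~\ref{thm:curve}. We write $S$ for the singular locus of $X$, and keep the notation $d$ and $\ell$ of the introduction.

\begin{lemma}\label{lem:curves}
Some coefficient of $Z_{\min}$ is at most $\ell$.
\end{lemma}

\begin{proof}
Let $D\subset X$ be an irreducible curve germ of multiplicity $\ell$. A general linear form has order $\ell$ on the normalization of $D$. Since $\nu$ is bijective, this is also the normalization of the strict transform $\widetilde D\subset\widetilde Y$. The exceptional part of the divisor of the linear form is anti-nef, so it is at least $Z_{\min}$. Thus $\ell$ is at least the coefficient of $Z_{\min}$ on any component that meets $\widetilde D$.
\end{proof}

\subsection{General plane sections}

Choose point blowups $\rho\colon Y'\to\widetilde Y$ over $E$ after which the maximal ideal of $(\C^3,0)$ generates an invertible sheaf $\mathcal O_{Y'}(-Z')$. Let $E'=\sum E'_v$ be the reduced exceptional curve of $Y'\to Y$, let $K'$ be the canonical class of $Y'$, and write $Z'=\sum Z'_vE'_v$.

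The linear forms generate $\mathcal O_{Y'}(-Z')$. So $Z'$ is anti-nef and, by Bertini's theorem, a general linear form $x$ has divisor $Z'+V$, where $V$ is a disjoint union of disks meeting $E'$ transversely at smooth points. We also require that the plane $\{x=0\}$ contain no branch of $S$ and not be a component of the tangent cone of $X$.

Complete $x$ to linear coordinates $(x,y,z)$ and put $f=F(0,y,z)$. The plane curve germ $W=\{f=0\}$ has multiplicity $d$. It is reduced, because $\nu$ is an isomorphism over $X\setminus S$ and $x$ vanishes simply on $V$. We choose $y$ and $z$ so that neither coordinate axis is tangent to $W$. A component of $V$ meeting $E'_v$ parametrizes injectively a branch of $W$ of multiplicity $Z'_v$. Therefore
\begin{equation}\label{eq:degree}
 \ell\leq d=V\cdot Z'=-Z'^2 .
\end{equation}

Fix a closed Milnor ball $\B\subset\C^2$ for $f$, in which $W$ meets $\{z=0\}$ and $\{\partial f/\partial z=0\}$ at most at the origin. Let $\Lambda=W\cap\partial\B$. For small $s\neq0$ put
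\[
 W_s=\{(y,z)\in\B: F(s,y,z)=0\},\qquad \mu=1-\chi(W_s).
\]
On the part of $Y'$ where $|x|$ is small and $(y,z)\in\B$, the function $x$ is proper and is a submersion along the boundary $(y,z)\in\partial\B$. Its zero fiber is the normal crossings divisor $Z'+V$. Its fiber $V_s$ over $s$ is smooth and maps homeomorphically onto $W_s$.

\begin{proposition}\label{prop:genus}
One has $\mu\leq1+(\kappa+1)d$.
\end{proposition}

\begin{proof}
Let $E_v^\circ$ be the complement in $E'_v$ of the other components of $E'+V$. By adjunction, $-\chi(E_v^\circ)=(K'+E'+V)\cdot E'_v$. The components of $V\setminus E'$ are punctured disks, so A'Campo's formula \cite{ACa} reads $\chi(V_s)=\sum Z'_v\chi(E_v^\circ)$. With \eqref{eq:degree} this gives
\[
 \mu-1=(K'+E')\cdot Z'+d .
\]

The cycle $Z=\rho_*Z'$ is anti-nef, since $Z\cdot E_v=Z'\cdot\rho^*E_v\leq0$. The difference $Z'-\rho^*Z$ is contracted by $\rho$ and hence orthogonal to $\rho^*Z$. It follows that $-Z^2\leq-Z'^2=d$.

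Moreover $K'+E'=\rho^*(K+E)+R$ with $R$ effective and supported on $E'$. Indeed, in a single blowup the new curve has coefficient $1$ or $0$, according as the center is a smooth point or a node of the exceptional curve. As $R\cdot Z'\leq0$, we obtain
\[
 (K'+E')\cdot Z'\leq(K+E)\cdot Z\leq\kappa\,(-Z^2)\leq\kappa d . \qedhere
\]
\end{proof}

\subsection{Singular points of the nearby sections}

The singular points $Q_1,\dots,Q_r$ of $W_s$ are the points of $S\cap\{x=s\}$. They are unibranch, because $V_s\to W_s$ is a bijective normalization. Let $\mu_j$ and $m_j$ be the Milnor number and the multiplicity of $(W_s,Q_j)$. Put $m=\max m_j$, with $m=1$ if $r=0$.

The set of points $(x,y,z)$ at which $F(x,\cdot,\cdot)$ has at least a given order is analytic. So, for small $s$, the multiplicity $m_j$ depends only on the branch of $S$ containing $Q_j$.

For $0<|c|\ll|s|$, the curve $\{F(s,y,z)=c\}\cap\B$ is a Milnor fiber of $f$. It is obtained from $W_s$ by replacing a cone at each $Q_j$ by the local Milnor fiber. Hence $W_s$ is connected and, as in \cite{Bob},
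\begin{equation}\label{eq:milnor}
 \mu(W)=\mu+\sum_{j=1}^r\mu_j .
\end{equation}

\begin{proposition}\label{prop:polar}
One has $\ell(m-1)\leq\mu+d-1$.
\end{proposition}

\begin{proof}
Let $h$ be a reduced plane curve germ at $(y_0,z_0)$, not divisible by $y-y_0$. By Teissier's lemma \cite[Chapter~II, Proposition~1.2]{Tei}, the intersection number of $h$ and $\partial h/\partial z$ equals $\mu(h)-1$ plus the intersection number of $h$ and $y-y_0$.

For $f$ at the origin this number is $\mu(W)+d-1$. For $F(s,\cdot,\cdot)$ at $Q_j$ it is at least $\mu_j+m_j-1$. Conservation of intersection numbers and \eqref{eq:milnor} give
\[
 \sum_{j=1}^r(m_j-1)\leq\mu+d-1 .
\]
This proves the claim if $r=0$. Otherwise some branch of $S$ has $m_j=m$ at each of its points in $\{x=s\}$. The number of those points is at least the multiplicity of the branch, which is at least $\ell$.
\end{proof}

\section{Knot cobordisms}\label{sec:cobordisms}

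In this section we assume $r\geq1$, so that $d\geq2$. A \emph{cobordism} between oriented links in $\Sph^3$ is a compact oriented smooth surface properly embedded in $\Sph^3\times[0,1]$ with these links at its two ends. Let $J$ be the connected sum of the knots of the branches $(W_s,Q_j)$, and let $T=T(d-1,d)$. Their Seifert genera satisfy
\[
 2g(J)=\sum_{j=1}^r\mu_j,\qquad 2g(T)=(d-1)(d-2).
\]
We join each of these knots to $\Lambda$. The first construction is the exterior cobordism of \cite[Section~3.2]{Por}; compare \cite{BL}.

\begin{lemma}\label{lem:exterior}
There is a connected cobordism from $J$ to $\Lambda$ with Euler characteristic $-\mu$.
\end{lemma}

\begin{proof}
Take disjoint Milnor balls around the points $Q_j$. Each meets the connected topological surface $W_s$ in a disk. So we can join the balls in the pattern of a tree by $r-1$ disjoint smooth arcs in the rest of $W_s$. Thicken each arc to a $1$-handle that meets $W_s$ in a band, and round the corners.

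The result is a smoothly embedded standard $4$-ball $\B'$ in the interior of $\B$. It meets $W_s$ in a topological disk, whose boundary is the knot $J\subset\partial\B'$. By the disk theorem, $\B\setminus\operatorname{int}\B'$ is diffeomorphic to $\Sph^3\times[0,1]$. The surface $W_s\setminus\operatorname{int}\B'$ is smooth and connected, and has Euler characteristic $\chi(W_s)-1=-\mu$. Its outer boundary is isotopic to $\Lambda$.
\end{proof}

For the torus knot we use a deformation of $W$ in place of the braid construction of \cite{Por}.

\begin{lemma}\label{lem:torus}
There is a cobordism from $T$ to $\Lambda$ with Euler characteristic $2g(T)-\mu(W)$, all of whose components meet $\Lambda$.
\end{lemma}

\begin{proof}
Let $c\neq0$ be a small regular value of $-f/z^{d-1}$ on $\B\setminus\{z=0\}$, and put
\[
 D=\{f+cz^{d-1}=0\}\cap\B .
\]
This curve meets $\{z=0\}$ only at the origin, so it is smooth elsewhere. Its boundary is isotopic to $\Lambda$.

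The series $f$ has order $d$ and contains the monomial $y^d$. Give $y$ and $z$ the weights $d-1$ and $d$. Then $y^d$ and $z^{d-1}$ have weight $d(d-1)$, and all other monomials of $f$ have larger weight. So $(D,0)$ is semiquasihomogeneous, with link $T$ and Milnor number $2g(T)$.

The argument for \eqref{eq:milnor} gives $\chi(D)=1-\mu(W)+2g(T)$. Removing a small open ball around the origin leaves a cobordism with the required Euler characteristic. A component missing $\partial\B$ would give a compact analytic curve in $\C^2$, which is impossible.
\end{proof}

\begin{corollary}\label{cor:cobordism}
There is a connected cobordism from $J$ to $T$ of genus $\mu+g(J)-g(T)$.
\end{corollary}

\begin{proof}
Reverse the cobordism of Lemma~\ref{lem:torus} and glue it along $\Lambda$ to that of Lemma~\ref{lem:exterior}. The result is connected and has two boundary circles. By \eqref{eq:milnor}, twice its genus is
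\[
 \mu+\mu(W)-2g(T)=2\mu+2g(J)-2g(T). \qedhere
\]
\end{proof}

\section{Knot Floer inequalities and curves of small multiplicity}\label{sec:floer}

Ozsv\'ath, Stipsicz and Szab\'o \cite{OSS} attach to each knot $P\subset\Sph^3$ a function $\Upsilon_P$ on $[0,2]$. We need three facts about its values at $\tau\in[0,1]$.
\begin{enumerate}
\item[(U1)] $\Upsilon$ is additive under connected sum. If knots $P$ and $P'$ are joined by a connected cobordism of genus $g$, then $|\Upsilon_P(\tau)-\Upsilon_{P'}(\tau)|\leq g\tau$ \cite[Propositions~1.8 and~1.9, Theorem~1.11]{OSS}.
\item[(U2)] If $P$ is the knot of a plane branch of multiplicity $a\geq2$, then $\Upsilon_P(\tau)=-g(P)\tau$ for $\tau\leq2/a$ \cite[Theorem~5 of the arXiv version]{Wan}.
\item[(U3)] If $P=T(n,n+1)$ and $i\geq0$ is an integer with $2i\leq n\tau\leq2i+2$, then $\Upsilon_P(\tau)+g(P)\tau=ni\tau-i(i+1)$ \cite[Proposition~6.3]{OSS}.
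\end{enumerate}

\begin{proposition}\label{prop:upsilon}
For every integer $i\geq0$,
\[
 (d-1)i-\mu\leq m\,\frac{i(i+1)}2 .
\]
\end{proposition}

\begin{proof}
If $r=0$, then $m=1$ and $\mu=\mu(W)\geq(d-1)^2$. The left side is then at most $i^2/4$.

Suppose $r\geq1$, and put $\tau=2/m\leq1$. By (U1) and (U2), $\Upsilon_J(\tau)=-g(J)\tau$. Applying (U1) to Corollary~\ref{cor:cobordism}, we find
\[
 \Upsilon_T(\tau)+g(T)\tau\leq\mu\tau .
\]
When $i$ increases by one, the expression $(d-1)i\tau-i(i+1)$ changes by $(d-1)\tau-2i-2$. So its maximum over $i\geq0$ is the value that occurs in (U3) for $n=d-1$. Hence $(d-1)i\tau-i(i+1)\leq\mu\tau$ for all $i\geq0$. Divide by $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
Put $t=\kappa+1\geq1$, so that $\mu\leq1+td$ by Proposition~\ref{prop:genus}. Proposition~\ref{prop:polar} and the bound $\ell\leq d$ give
\[
 \ell m\leq\ell+\mu+d-1\leq(t+2)d .
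\]
Proposition~\ref{prop:upsilon} gives
\[
 (i-t)d\leq(i+1)\Bigl(1+\frac{mi}2\Bigr).
\]
Multiply the second inequality by $\ell/d\leq1$ and use the first. This yields
\[
 (i-t)\ell\leq(i+1)\Bigl(1+\frac{(t+2)i}2\Bigr).
\]
Now take $i=\lceil2t\rceil$. Then $i\geq2$, $i-t\geq i/2$ and $i+1<2t+2$. Therefore
\[
 \ell\leq(i+1)\Bigl(t+2+\frac2i\Bigr)<(2t+2)(t+3)=2(\kappa+2)(\kappa+4).
\]
The assertion about $Z_{\min}$ follows from Lemma~\ref{lem:curves}.
\end{proof}

\section{Graphs with strings and proof of the Threshold Theorem}\label{sec:graphs}

\subsection{Anti-nef cycles}

Consider a good resolution graph obtained from a connected graph $\Gamma_0$ by attaching strings of orders $a_1\leq\dots\leq a_k$. Put $a=a_k$. If the $i$-th string has self-intersections $-c_1,\dots,-c_p$, read from $\Gamma_0$ outwards, define $b_i$ by
\[
 \frac{a_i}{b_i}=c_1-\cfrac1{c_2-\cfrac1{\ddots-\cfrac1{c_p}}}\,.
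\]

For a vertex $v$ of $\Gamma_0$, let $U_v$ be the rational cycle that agrees with $E_v$ on $\Gamma_0$ and is orthogonal to all curves of the strings. It vanishes on the strings not attached to $v$. If the $i$-th string is attached to $v$, the coefficients of $U_v$ along it decrease from $b_i/a_i$ to $1/a_i$.

Let $M$ be the matrix $(-U_v\cdot U_w)$, indexed by the vertices of $\Gamma_0$. It is obtained from $(-E_v\cdot E_w)$ by subtracting $b_i/a_i$ from the diagonal entry at $v$, for each string attached to $v$. It is a Schur complement of the negative of the full intersection matrix. So it is positive definite and, with $L$ denoting the link,
\begin{equation}\label{eq:det}
 \det M=\frac{|\operatorname{Tors}H_1(L;\mathbb Z)|}{a_1\cdots a_k}.
\end{equation}
Finally, let $g_v$ be the genus of $E_v$ and $\delta_v$ the valency of $v$ in the whole graph, and put
\[
 \theta_v=(K+E)\cdot U_v=2g_v-2+\delta_v-\sum_{i\text{ attached to }v}\frac1{a_i}.
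\]
The second equality holds because $K+E$ has degree $-1$ on the last curve of each string and degree $0$ on its other curves.

\begin{lemma}\label{lem:strings}
Let $Z$ be anti-nef, and let $\zeta=(\zeta_v)$ be the vector of its coefficients on $\Gamma_0$.
\begin{enumerate}
\item[(i)] All entries of $M\zeta$ are nonnegative, and one of them is at least $1/a$.
\item[(ii)] Every coefficient of $Z$ is at least $(\min\zeta)/a$.
\item[(iii)] $-Z^2\geq(\min\zeta)/a$ and $(K+E)\cdot Z\leq\sum\theta_v\zeta_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $Z=U+G$ with $U=\sum\zeta_vU_v$. The cycle $G$ is supported on the strings, so it is orthogonal to every $U_v$. It has nonpositive intersection with every curve of the strings, so $G\geq0$ by negative definiteness.

The entry of $M\zeta$ at $v$ is $-U\cdot U_v=-Z\cdot U_v\geq0$. Some exceptional curve $E_w$ has $-Z\cdot E_w\geq1$, and it occurs in some $U_v$ with coefficient at least $1/a$. This proves (i).

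Part (ii) follows from $Z\geq U$.

For (iii), we have $-Z^2=\zeta\cdot M\zeta-G^2\geq(\min\zeta)/a$ by (i). Also $(K+E)\cdot G\leq0$, since $K+E$ has nonpositive degree on the curves of the strings.
\end{proof}

\subsection{Seifert links}

When $\Gamma_0$ is a single vertex, of genus $g$, the link is a Seifert manifold. The matrix $M$ is then a number $\varepsilon>0$, the negative of the orbifold Euler number. The number
\[
 \theta=2g-2+\sum_{i=1}^k\Bigl(1-\frac1{a_i}\Bigr)
\]
is the negative of the Euler characteristic of the base orbifold.

We use the following theorem of Neumann \cite[Theorem~1]{Neu}: except for cyclic quotient and cusp singularities, whose local fundamental groups are solvable, the fundamental group of the link determines the minimal good resolution graph. The exceptions do not arise when $\theta>0$.

\begin{proposition}\label{prop:seifert}
If a Seifert singularity link with $k\geq1$ and $\theta>0$ is a hypersurface link, then
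\[
 \frac1\varepsilon<2a^2(\theta a+2)(\theta a+4).
\]
\end{proposition}

\begin{proof}
Suppose it is the link of $X\subset\C^3$. By Lemma~\ref{lem:homeo} and Neumann's theorem, the normalization of $X$ has the given star-shaped graph. By Lemma~\ref{lem:strings}(i), the central coefficient of any anti-nef cycle is at least $1/(\varepsilon a)$. By (ii), every coefficient of $Z_{\min}$ is at least $1/(\varepsilon a^2)$. By (iii), $\kappa\leq\theta a$. Apply Theorem~\ref{thm:curve}.
\end{proof}

The next construction removes one variable from the Brieskorn--Hamm equations at the price of a cuspidal edge.

\begin{proposition}\label{prop:four}
For pairwise coprime $a_1,a_2,a_3,a_4\geq2$, the link of
\[
 X=\bigl\{(x^{a_1}+y^{a_2}+z^{a_3})^{a_4}=(x^{a_1}+2y^{a_2})^{a_4+1}\bigr\}\subset\C^3
\]
is homeomorphic to $\Sigma(a_1,a_2,a_3,a_4)$.
\end{proposition}

\begin{proof}
Define $Y\subset\C^4$ by
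\[
 x^{a_1}+y^{a_2}+z^{a_3}=w^{a_4+1},\qquad x^{a_1}+2y^{a_2}=w^{a_4}.
\]
Give the variables the weights $1/a_1,\dots,1/a_4$. The term $w^{a_4+1}$ has weight greater than one. The other terms form a Brieskorn--Hamm system with coefficient matrix
\[
 \begin{pmatrix}1&1&1&0\\1&2&0&-1\end{pmatrix},
\]
all of whose maximal minors are nonzero. Such a system, with terms of higher weight added, defines an isolated complete intersection singularity with link $\Sigma(a_1,a_2,a_3,a_4)$ \cite[Theorem~2.1]{NW}.

The map $w\mapsto(w^{a_4+1},w^{a_4})$ is a bijection from $\C$ onto the curve $\{u^{a_4}=v^{a_4+1}\}$. So forgetting $w$ is a finite bijection $Y\to X$. As in Lemma~\ref{lem:homeo}, the two links are homeomorphic.
\end{proof}

\subsection{Proof of the Threshold Theorem and its consequences}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
For $k=3$ take $x^{a_1}+y^{a_2}+z^{a_3}=0$. For $k=4$ use Proposition~\ref{prop:four}. This proves (i).

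Let $k\geq5$. The sphere $\Sigma(a_1,\dots,a_k)$ has $g=0$ and $\theta>0$, and $1/\varepsilon=a_1\cdots a_k$ by \eqref{eq:det}. Moreover
\[
 \theta a_k+4=(k-2)a_k-\sum_{i=1}^k\frac{a_k}{a_i}+4\leq(k-2)a_k .
\]
If the sphere is a hypersurface link, Proposition~\ref{prop:seifert} gives $a_1\cdots a_k<2(k-2)^2a_k^4$. This is (ii).

The number of $k$-tuples of positive integers with product less than $2(k-2)^2N^4$ is $O\bigl(N^4(\log N)^{k-1}\bigr)$. The number of pairwise coprime tuples $2\leq a_1<\dots<a_k\leq N$ is asymptotic to a positive multiple of $N^k$ \cite{Tot}. This proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dimension}]
Let $Y_0\subset\C^5$ be a Brieskorn--Hamm singularity whose exponents are pairwise coprime and violate \eqref{eq:threshold}. One may take $(25,27,28,29,31)$, since
\[
 25\cdot27\cdot28\cdot29=548100>536238=18\cdot31^3 .
\]
Suppose that $(X,0)\subset(\C^3,0)$ is homeomorphic to $(Y_0,0)$. By Lemma~\ref{lem:homeo}, the normalization of $X$ has the same local fundamental group as $Y_0$. By Neumann's theorem it has the same graph, and hence the same link. This contradicts Theorem~\ref{thm:threshold}(ii). An injective holomorphic germ $Y_0\to\C^3$ would be a homeomorphism onto a surface germ, so there is none.

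The last assertion is the usual general projection argument. Let $Y\subset\C^n$ be a normal surface. Consider the triples $(A,p,q)$, where $A\colon\C^n\to\C^4$ is linear and $p\neq q$ are points of $Y$ with $Ap=Aq$. They form a space of the same dimension as the space of maps $A$. So for some $A$ the set of such pairs $(p,q)$ has dimension at most zero. This set is the complement of the diagonal in an analytic subset of $Y\times Y$. Hence it does not accumulate at $(0,0)$, and $A$ is injective on $Y$ near $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
Let $n$ be the number of vertices of $\Gamma_0$. The constants $\gamma,C_1,C_2$ below are positive and depend only on $\Gamma_0$ and $k$.

Consider the symmetric matrices with the same off-diagonal entries as $M$ and with $v$-th diagonal entry in $[0,-E_v^2]$. They form a compact family that contains $M$ and depends only on $\Gamma_0$. Since $\Gamma_0$ is connected, the Perron--Frobenius theorem shows that the least eigenvalue $\lambda$ of each of them is simple. It has an eigenvector $u$ with positive entries of sum one. By compactness there is $\gamma>0$ such that all entries of $u$ are at least $\gamma$ and all other eigenvalues are at least $\lambda+\gamma$. For $M$ we have $\lambda>0$, and so $\lambda\gamma^{n-1}\leq\det M$.

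Let $Z$ be anti-nef, with $\zeta$ as in Lemma~\ref{lem:strings}. By part (i) of that lemma,
\[
 \lambda\max\zeta\geq\lambda\,u\cdot\zeta=u\cdot M\zeta\geq\gamma/a .
\]
If $v$ and $w$ are adjacent in $\Gamma_0$, then $Z\cdot E_v\leq0$ implies $\zeta_w\leq(-E_v^2)\zeta_v$. Hence $\max\zeta\leq C_1\min\zeta$. Parts (ii) and (iii) now show that every coefficient of $Z_{\min}$ is at least $\gamma^n/(C_1a^2\det M)$, and that $\kappa\leq C_2a$. Theorem~\ref{thm:curve} gives $1/\det M\leq Ca^4$. By \eqref{eq:det}, this is the required inequality.

For sharpness, take the spheres $\Sigma(6j+1,6j+2,6j+3,6j+5)$ with $j\geq1$. They are hypersurface links by Proposition~\ref{prop:four}, and $a_1a_2a_3a_4/a_4^4\to1$ as $j\to\infty$. Their central curve has self-intersection $-\varepsilon-\sum b_i/a_i\geq-4$, so infinitely many of them share the same $\Gamma_0$.
\end{proof}

\begin{remark}
For these spheres the two sides of the inequality in Proposition~\ref{prop:seifert} have ratio tending to $8$. In particular, the quadratic dependence on $\kappa$ in Theorem~\ref{thm:curve} cannot be improved.

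Nonisolated singularities are essential in these examples. If $X$ has an isolated singularity, then $(d-1)^2\leq\mu\leq1+(\kappa+1)d$, so that $\ell\leq d\leq\kappa+3$. For a homology sphere with four singular fibers, Lemmas~\ref{lem:curves} and~\ref{lem:strings} then give $a_1a_2a_3\leq2a_4^2$. Thus almost all of the spheres with $k=4$ are realized in $\C^3$ only by nonnormal surfaces.
\end{remark}

\end{document}
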